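\documentclass{amsart}

\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{lemdef}[subsubsection]{Lemma-Definition}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{exs}[subsubsection]{Examples}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ko}{K^\circ}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[$p$-adic Pfaffian functions]{B\'ezout Bounds and Wilkie's Conjecture for $p$-adic Pfaffian Functions}
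\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic counterpart of Khovanskii's theorem. On a suitable
fixed polydisc over $\Cp$, a system of polynomials of degree $d$ in
the members of a Pfaffian chain has at most $Cd^\kappa$ isolated
zeros. From this we obtain the $p$-adic form of Wilkie's conjecture:
the transcendental part of a set definable in the exponential ring
$\Zp$, or in the expansion of $\Zp$ by any restricted Pfaffian chain,
contains at most $C(\log H)^\kappa$ rational points of height at most
$H$. The main step is a Rolle theorem for affinoid curves. It rests on
the classical analysis of functions of one variable by means of annuli and
strong units; compare [Cluckers, Lipshitz, \textit{Fields with analytic
structure}, J.~Eur.~Math.~Soc. \textbf{13} (2011) 1147--1223].
\end{abstract}

\maketitle

\section{Introduction}

The questions treated here were first asked over the real numbers. By
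Khovanskii's theorem \cite{Kh}, the number of nondegenerate solutions
of a system of polynomials of degree $d$ in the members of a fixed
real Pfaffian chain, for example in $x_1,\dots,x_n$,
$e^{x_1},\dots,e^{x_n}$, is bounded by a polynomial in $d$. By the
theorem of Pila and Wilkie \cite{PW}, the transcendental part of a set
definable in an $o$-minimal structure has $O(H^\epsilon)$ rational
points of height at most $H$. Wilkie conjectured in \cite{PW} that for
the real exponential field $H^\epsilon$ can be replaced by a power of
$\log H$. This was proved for the restricted exponential and sine in
\cite{BN}, and in full in \cite{BNZ}. Both proofs depend on
Khovanskii's bound.

In \cite{DD} the theory of $p$-adic subanalytic sets was founded, and
in \cite{CL} it was placed in a general theory of Henselian fields
with analytic structure. These theories give, for each $d$, some bound
for the number of isolated solutions of a $p$-adic exponential system
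of degree $d$. They say nothing about the growth of the bound with
$d$.

In one variable, the number of zeros of an exponential polynomial in a
fixed disc, smaller than the disc of convergence of $\exp$, is at most
a constant times the number of its coefficients, see \cite{PR}. In
several variables, fewnomial systems were studied in \cite{Ro}. In
\cite{Ma} computable bounds for analytic systems were obtained by
tropical methods and applied to effective model completeness. To our
knowledge, no bound polynomial in $d$ was known for $p$-adic
exponential systems in several variables.

In \cite{CCL} the Pila--Wilkie theorem was proved for subanalytic sets
over $\Qp$. It was made uniform in large $p$ in \cite{CFL}; see
\cite{Cl} for a recent survey. In \cite{BCN} the analogue of Wilkie's
conjecture was proved over $\mathbb C((t))$, where the residue
characteristic is zero. In \cite{BK} rational points of rigid analytic
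sets were counted by means of Noether normalization, and were placed
on a hypersurface of degree polynomial in $\log H$. This is presented
there as a first step towards polylogarithmic counting over $p$-adic
fields.

In this paper we prove both $p$-adic statements, for every prime $p$
and in all dimensions. The number of isolated zeros of a Pfaffian
system of degree $d$, on a fixed small polydisc over $\Cp$, is at most
$Cd^\kappa$ (Theorems \ref{bezout} and \ref{bezoutexp}). If
$X\subset\Zp^n$ is definable from the ring operations and
$x\mapsto\exp(2px)$, or from any restricted Pfaffian chain, and
$F\subset\Qp$ is a number field, then
$$
\#X^\tr(F,H)\leq C(\log H)^\kappa\qquad(H\geq3)
$$
(Theorem \ref{wilkie}). For existentially definable sets we prove this
over any finite extension of $\Qp$, with a bound that is also
polynomial in the degree of the equations (Theorem \ref{count}).

The method uses a classical factorization on annuli, which is
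generalized in Section 5 of \cite{CL}. There, questions in many
variables are reduced to functions of one variable, and the line is
cut into annuli on which each function is a rational function times a
strong unit. We apply this factorization simultaneously to a function
$\phi$ on a curve and to its derivative. On an annulus where $\phi$ is
$au^m$ times a strong unit and $m\neq0$, the sizes of $\phi$ and of
$u\,d\phi/du$ differ by a factor of at most $|m|_\infty$. Thus the
integer $m$ enters the error, on the logarithmic scale, only through
its logarithm, while $m$ itself is the slope of $\log|\phi|$. Hence
$m$ cannot remain large on a long range of radii unless the derivative
is equally steep. This replaces the real theorem of Rolle.

In Section \ref{prelim} we recall what we need about polydiscs and
annuli. In Section \ref{rollesec} we prove the Rolle theorem. A
function and its differential are compared on annuli in a similar way
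in the Chabauty--Coleman method, see \cite{KRZ}, and in the theory of
the different, see \cite{CTT}. In Section \ref{pfaffsec} we prove the
B\'ezout bounds by the induction of \cite{Kh}, which was carried out
for complex germs in \cite{Ga}. In Section \ref{countsec} we count
rational points. There we use the determinants of \cite{BP}, combined
with normalization as in \cite{BN} and \cite{BK}, and a stratification
in the manner of \cite{GV}. The passage from existentially definable
sets to all definable sets uses a model completeness theorem of
Macintyre and Mariaule \cite{Ma}.

\subsection*{Notation}
The norm on $\Cp$ is $|\cdot|$, with $|p|=1/p$, and $\bD$ is the
closed unit disc. We write $|\cdot|_\infty$ for the real absolute
value, so that $|m|\geq1/|m|_\infty$ for a nonzero integer $m$. A
\emph{polydisc} is a closed polydisc over $\Cp$ whose radii are all
equal and lie in $p^\bQ$. We identify it with $\bD^n$ by an affine
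change of coordinates when convenient. Analytic spaces are reduced
rigid spaces over $\Cp$, points are $\Cp$-points, and $\cO(Z)$ is the
ring of analytic functions on $Z$. For $b=\sum b_nx^n\in\cO(\bD)$ and
$0<s\leq1$ put $|b|_s=\max|b_n|s^n$. Piecewise affine functions have
finitely many pieces.

\section{Polydiscs and annuli}\label{prelim}

The facts collected in this section are standard.

\subsection{Polydiscs}

\begin{prop}[Normalization]\label{norm}
Let $Z$ be an affinoid space of pure dimension $e$, with a finite
morphism $Z\to\bD^N$.

{\em (i)} There is a nonempty Zariski open set of $e\times N$ matrices
over the residue field such that every matrix over $\bD$ with
reduction in this set defines a finite morphism $\ell\colon Z\to\bD^e$.

{\em (ii)} Such an $\ell$ maps each irreducible component of $Z$ onto
$\bD^e$. If $\Delta$ is its degree, then its fibers outside a proper
analytic subset have exactly $\Delta$ points.

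{\em (iii)} Each $g\in\cO(Z)$ with $|g|\leq1$ is a zero of a monic
polynomial of degree $\Delta$ whose coefficients lie in $\cO(\bD^e)$
and have norm at most $1$.
\end{prop}

\begin{proof}
A morphism of affinoids is finite if and only if its reduction is
finite (\cite{BGR}, 6.3.5). So (i) is linear Noether normalization for
the reduction of $Z$. Part (ii) holds by dimension, and because the
characteristic is zero. For (iii) take the characteristic polynomial
of $g$ and apply \cite{BGR}, Proposition 3.8.1.7, to each component.
Compare \cite{CL}, Section 5.2.
\end{proof}

\begin{lem}[Perturbation]\label{perturb}
Let $B$ be a polydisc of dimension $n$, let $G\in\cO(B)^n$ have at
least $N$ isolated zeros, and let $0\neq h\in\cO(B)$. Then for some
$\epsilon\in\Cp^n$ the map $G-\epsilon$ has at least $N$ zeros at
which neither $h$ nor the Jacobian determinant of $G$ vanishes.
\end{lem}

\begin{proof}
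Each isolated zero has a connected affinoid neighborhood on which $G$
is a finite surjection onto a small polydisc around $0$. We may take
these neighborhoods disjoint, and the small polydisc the same for all
of them. On each, the Jacobian determinant is not identically zero,
since the characteristic is zero. So the zeros of its product with $h$
map to a proper analytic subset. Choose $\epsilon$ outside these
finitely many subsets.
\end{proof}

\subsection{Annuli}

\begin{prop}[Strong units]\label{annulus}
Let $g$ be an analytic function without zeros on an open annulus $A$
with coordinate $u$. Then
$$
g=au^m(1+h),\qquad a\in\Cp^\times,\quad m\in\mathbb Z,\quad
|h|<1\text{ on }A.
$$
We call $m$ the \emph{exponent} of $g$. Moreover:

{\em (i)} If $m\neq0$, then $g$ takes each value $c$ with
$|c|\in|g(A)|$ exactly $|m|_\infty$ times, counted with multiplicity.

{\em (ii)} If $dg/du$ has no zeros on $A$, then
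$|m|\leq|ug^{-1}\,dg/du|\leq1$ on $A$.
\end{prop}

\begin{proof}
The factorization is the case without zeros of \cite{CL}, Lemma 5.4.2,
applied on smaller annuli; over $\Cp$ it is classical. It says that in
the Laurent series $g=\sum a_nu^n$ the term $a_mu^m$ is strictly the
largest at every radius. Part (i) is read off the Newton polygon of
$g-c$. In (ii) the function $u\,dg/du=\sum na_nu^n$ has no zeros. So
its absolute value is that of its largest term, which lies between
$|m|\,|g|$ and $|g|$.
\end{proof}

We use simultaneous semistable reduction in the following form, see
\cite{CTT}, Section 3.

\begin{prop}\label{semistable}
Let $C$ be a smooth affinoid curve, $x\colon C\to\bD$ a finite
morphism, and $\rho\in p^\bQ$ with $\rho<1$. There are radii
$\rho=s_0<\dots<s_k=1$ such that, for each $i$, the inverse image of
$\{s_{i-1}<|x|<s_i\}$ is a finite disjoint union of open annuli.
\end{prop}

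On each of these annuli we choose the coordinate $u$ so that the
exponent $e$ of $x$ is positive. By Proposition \ref{annulus}, the
exponents $e$ of the annuli over a given interval add up to the degree
of $x$, and the conclusion persists when further radii are inserted.

\section{A Rolle theorem for affinoid curves}\label{rollesec}

Throughout this section $C$ is a smooth affinoid curve, not
necessarily connected, and $x\colon C\to\bD$ is finite of degree
$\Delta$. We fix $\rho\in p^\bQ$ with $\rho<1$ and put
$L=\log(1/\rho)$. Slopes of piecewise affine functions are taken from
the right.

\subsection{Definitions}

\begin{defn}[Valency]
A meromorphic function $\psi$ on $C$ is \emph{$z$-valent} if
$\psi^{-1}(c)$ has at most $z$ points for all but finitely many
$c\in\Cp$.
\end{defn}

\begin{lemdef}[Profile]\label{profile}
Let $g$ be a meromorphic function on $C$ that is not identically zero
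on any component. There are unique continuous piecewise affine
functions $g_1\geq\dots\geq g_\Delta$ on $[-L,0]$ with the following
property. For all $a\in\bD$ with $|a|$ in $[\rho,1]$ and outside a
finite set, the numbers $g_j(\log|a|)$ are the values of $\log|g|$ on
$x^{-1}(a)$, repeated with multiplicity. We call $(g_j)$ the
\emph{profile} of $g$.

If $g$ is analytic, then each sum $G_j=g_1+\dots+g_j$ is convex and
nondecreasing, and $g$ has at most $G_\Delta'(-L)$ zeros in
$x^{-1}(\rho\bD)$.
\end{lemdef}

\begin{proof}
Suppose first that $g$ is analytic. The module $\cO(C)$ is free of
rank $\Delta$ over the principal ideal domain $\cO(\bD)$. Let
$T^m+b_1T^{m-1}+\dots+b_m$ be the characteristic polynomial of the
$j$-th exterior power of multiplication by $g$. Note that $b_m\neq0$.
At a point $a$, its roots are the products of $j$ of the values of $g$
on $x^{-1}(a)$. So the largest of these products has absolute value
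$\max_k|b_k(a)|^{1/k}$. Put
$$
G_j(\lambda)=\max_k\frac1k\log|b_k|_{\exp\lambda}.
$$
This function is piecewise affine, convex and nondecreasing. We have
$|b_k(a)|=|b_k|_{|a|}$ for all $k$ when $|a|$ is outside a finite set.
Hence $g_j=G_j-G_{j-1}$, with $G_0=0$, is as required. For $j=\Delta$
the only coefficient is, up to sign, the norm of $g$. So
$G'_\Delta(-L)$ is the number of zeros of the norm in $\rho\bD$,
counted with multiplicity.

A meromorphic $g$ is the quotient of an analytic function by an
element $b$ of $\cO(\bD)$, and we subtract $\log|b|_{\exp\lambda}$
from the profile of the numerator. Uniqueness follows from continuity.
\end{proof}

\subsection{The theorem}

\begin{thm}[Rolle theorem]\label{rolle}
Let $\phi\in\cO(C)$ be nonconstant on each component. Suppose that
$$
d\phi=\mu\psi\,dx,
$$
where $\mu\in\cO(C)$ satisfies $|\mu|=1$ everywhere and $\psi$ is a
$z$-valent meromorphic function. Then $\phi$ has at most
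$2^{24}(1+L^{-2})(\Delta+z)^{12}$ zeros in $x^{-1}(\rho\bD)$.
\end{thm}

\begin{rem}
It would not be enough to bound the number of zeros of $d\phi$. The
function $u^m-c$ on a closed annulus can have $m$ zeros, and its
differential has none. Note also that no hypothesis is made on the
genus of $C$ or on the ramification of $x$.
\end{rem}

The proof needs one lemma. Under the hypotheses of the theorem, let
$(v_j)$ be the profile of $\phi$ and $(w_j)$ the profile of $x\psi$.

\begin{lem}\label{compare}
{\em (i)} Each $w_i$ is Lipschitz with constant $z+1$.

{\em (ii)} For all but finitely many $\lambda$, and each $j$ with
$v_j'(\lambda)\neq0$, there is an $i$ such that
$$
|v_j(\lambda)-w_i(\lambda)|_\infty\leq
\log\big(\Delta\max(1,|v_j'(\lambda)|_\infty)\big).
$$
\end{lem}

\begin{proof}
Choose radii as in Proposition \ref{semistable}. Insert the radii of
the finitely many zeros of $\phi$, $d\phi$ and $dx$. Let $A$ be one of
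the resulting annuli, and let $e$, $m$, $k$ be the exponents of $x$,
$\phi$, $\psi$ on $A$. Then $\log|\phi|$ and $\log|x\psi|$ are affine
functions of $\lambda=\log|x|$ on $A$, with slopes $m/e$ and $1+k/e$.
Over each interval, the profiles are obtained by listing these affine
functions, each $e$ times, and sorting their values.

If $k\neq0$, then $d\psi$ has finitely many zeros on the component of
$C$ containing $A$. By Proposition \ref{annulus}(i), infinitely many
values are then taken by $\psi$ at $|k|_\infty$ distinct points. So
$|k|_\infty\leq z$ in all cases. As the $w_i$ are continuous, this
proves (i).

On $A$ we have
$$
\Big|\frac{x\psi}{\phi}\Big|=
\Big|\frac u\phi\frac{d\phi}{du}\Big|\cdot
\Big|\frac ux\frac{dx}{du}\Big|^{-1}.
$$
By Proposition \ref{annulus}(ii), this lies between $|m|$ and $1/|e|$.
If $m\neq0$, we obtain
$$
-\log|m|_\infty\leq\log|x\psi|-\log|\phi|\leq\log\Delta.
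$$
Near all but finitely many $\lambda$, the function $v_j$ agrees with
$\log|\phi|$ on one annulus $A$. For this annulus
$|m|_\infty=e|v_j'(\lambda)|_\infty\leq\Delta|v_j'(\lambda)|_\infty$,
and $\log|x\psi|$ is one of the $w_i(\lambda)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rolle}]
Put $V_j=v_1+\dots+v_j$, and
$$
S(\lambda)=\sum_{j=1}^\Delta V_j'(\lambda)\qquad(-L\leq\lambda<0).
$$
By Lemma-Definition \ref{profile}, each $V_j'$ is nonnegative,
nondecreasing and bounded, and the number of zeros in question is at
most $S(-L)$. Suppose, for a contradiction, that $S(-L)$ exceeds the
stated bound.

We first find an interval on which $S$ hardly grows. This is the
argument of Borel's growth lemma (see \cite{Ha}). Put
$\eta=1/(2\Delta^2)$ and $\lambda_0=-L$. Define
$\lambda_{k+1}=\lambda_k+S(\lambda_k)^{-1/2}$, continuing as long as
$S(\lambda_{k+1})>(1+\eta)S(\lambda_k)$. Since
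$(1+\eta)^{-1/2}\leq1-\eta/4$, the sum of the steps is at most
$$
S(-L)^{-1/2}\sum_{k\geq0}(1+\eta)^{-k/2}\leq8\Delta^2S(-L)^{-1/2}<L.
$$
So all the points constructed lie in $[-L,0)$. As $S$ is bounded, the
construction stops. We obtain an interval
$I=[\lambda_k,\lambda_{k+1}]$ of length $S^{-1/2}$, where
$S:=S(\lambda_k)\geq S(-L)$, on which $S(\lambda)\leq(1+\eta)S$. In
particular, each $V_j'$ increases by at most $\eta S$ on $I$.

At $\lambda_k$ some $V_{j_0}'$ is at least $S/\Delta$, and hence some
$v_j'$ is at least $S/\Delta^2$. Since $v_j=V_j-V_{j-1}$, we have
$$
\frac S{2\Delta^2}\leq v_j'\leq2S\qquad\text{on }I.
$$
So $v_j(I)$ is an interval of length at least $S^{1/2}/(2\Delta^2)$.
By Lemma \ref{compare}, all but finitely many of its points lie within
$(z+1)S^{-1/2}+\log(2\Delta S)$ of one of the $\Delta$ numbers
$w_i(\lambda_k)$. Therefore
$$
\frac{S^{1/2}}{2\Delta^2}\leq
2\Delta\big((z+1)S^{-1/2}+\log(2\Delta S)\big).
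$$
As $S\geq2\Delta$, we have $\log(2\Delta S)\leq2\log S\leq8S^{1/4}$,
and so
$$
S\leq4\Delta^3(z+1)+32\Delta^3S^{3/4}.
$$
But $S>2^{24}(\Delta+z)^{12}$, which makes each term on the right
smaller than $S/2$. This is the contradiction.
\end{proof}

\section{Pfaffian functions}\label{pfaffsec}

\subsection{Definitions and examples}

\begin{defn}[B\'ezout function]\label{defalg}
A \emph{Noetherian algebra} on a polydisc $B\subset\Cp^n$ is an
algebra $R=\Cp[x_1,\dots,x_n,f_1,\dots,f_r]\subset\cO(B)$, given with
its generators, that is closed under the partial derivatives
$\partial_j$. Write $R_d$ for the set of polynomials of degree at most
$d$ in the generators. There is an $\alpha\geq0$ with
$\partial_jR_d\subset R_{d+\alpha}$ for all $j$ and $d$. For $d\geq1$,
let $b_R(d)$ be the supremum of the number of isolated common zeros in
$B$ of $n$ elements of $R_d$.
\end{defn}

The function $b_R$ is nondecreasing and at least $1$. It does not
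increase when $B$ is shrunk.

\begin{defn}[Pfaffian chain]
Analytic functions $f_1,\dots,f_r$ near a point of $\Cp^n$ form a
\emph{Pfaffian chain} if each $\partial_jf_i$ is a polynomial in
$x,f_1,\dots,f_i$.
\end{defn}

\begin{exs}
On suitable discs, the following are Pfaffian chains: $(e^x)$;
$(1/x,\log x)$; $(1/x,x^\beta)$; and $(P^{-1/2},\int P^{-1/2}dx)$ for
a polynomial $P$. The polylogarithms also belong to Pfaffian chains.
Concatenations of Pfaffian chains, and their compositions with linear
maps, are Pfaffian chains.
\end{exs}

\subsection{The B\'ezout bounds}

The following proposition removes one transcendental function at the
cost of one more variable.

\begin{prop}\label{step}
Let $R$ be a Noetherian algebra on $\bD^{n+1}$, and let $\omega$ be a
nowhere vanishing $1$-form with coefficients in $R$. Suppose that
$d\phi=\mu\omega$ with $\phi,\mu\in\cO(\bD^{n+1})$ and $\mu$ a unit.
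Let $\rho\in p^\bQ$ with $\rho<1$. Let $\Gamma\subset\rho\bD^{n+1}$ be
the graph of an analytic function on a polydisc of dimension $n$, and
suppose that $\phi=0$ on $\Gamma$.

Then the restrictions to $\Gamma$ of any $P_1,\dots,P_n\in R_d$ have
at most $c\,b_R(cd)^{12}$ isolated common zeros. The integer $c$
depends only on $n$, $\alpha$, the degrees of the coefficients of
$\omega$, and a positive lower bound for $\log(1/\rho)$.
\end{prop}

\begin{proof}
A unit on a polydisc has constant absolute value, so after scaling
$\phi$ we have $|\mu|=1$. Suppose that there are $N\geq1$ isolated
zeros. By Lemma \ref{perturb}, after changing the constant terms of
the $P_i$, we may assume that we have $N$ nondegenerate zeros on
$\Gamma$. The tangent space of $\Gamma$ is the kernel of $d\phi$. So
$dP_1,\dots,dP_n,d\phi$ are independent at these $N$ points.

Let $C$ be the normalization of the union of the irreducible
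components of $\{P=0\}\subset\bD^{n+1}$ through these points. It is a
smooth affinoid curve, and $\phi$ is nonconstant on each of its
components. Outside a finite set $E\subset C$, the $dP_i$ are
independent, and $C$ is identified with an open subset of $\{P=0\}$.

By Proposition \ref{norm} there is a linear form $\ell$ with
coefficients in $\bD$ that is finite from $C$ to $\bD$. Let $\Delta$
be its degree. For general $a$, the $\Delta$ points of $\ell^{-1}(a)$
avoid $E$, so they are isolated zeros of $(P,\ell-a)$. Thus
$\Delta\leq b_R(d)$.

For a $1$-form $\theta$ let $J_\theta$ be the determinant of
$(dP_1,\dots,dP_n,\theta)$. Both $J_\omega$ and $J_{d\ell}$ lie in
$R_{c_0d}$, where $c_0\geq1$ depends only on $n$, $\alpha$ and the
degrees in $\omega$. On $C$ we have
$$
d\phi=\mu\psi\,d\ell,\qquad\psi=J_\omega/J_{d\ell}.
$$
For all but finitely many $a$, the set $\psi^{-1}(a)$ is finite and
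avoids $E$ and the zeros of $J_{d\ell}$. Its points are then isolated
zeros of $(P,J_\omega-aJ_{d\ell})$. So $\psi$ is $b_R(c_0d)$-valent.

Our $N$ points are zeros of $\phi$ on $C$ with $|\ell|\leq\rho$. Apply
Theorem \ref{rolle} with $x=\ell$.
\end{proof}

\begin{thm}[B\'ezout bound]\label{bezout}
Let $f_1,\dots,f_r$ be a Pfaffian chain near a point $a\in\Cp^n$.
There are a polydisc $B$ centered at $a$ and a constant $C$ such that
$R=\Cp[x,f_1,\dots,f_r]$, as an algebra on $B$, satisfies
$$
b_R(d)\leq Cd^\kappa\quad\text{for all }d\geq1,\qquad
\kappa=12^r(n+r).
$$
\end{thm}

\begin{proof}
We use induction on $r$, for all $n$ at once. The case $r=0$ is
B\'ezout's inequality. Let $r\geq1$. Put $f=f_r$ and
$A=\Cp[x,f_1,\dots,f_{r-1}]$. By induction, $R'=A[y]$ satisfies
$b_{R'}(d)\leq C'd^{\kappa/12}$ on every sufficiently small polydisc
$B'\subset\Cp^{n+1}$ centered at $a'=(a,f(a))$. Each element of $R_d$
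is the restriction of an element of $R'_d$ to the graph of $f$.

Suppose first that $f$ is algebraic over $A$. Choose a nonzero
$Q\in A[y]$ of least degree in $y$ with $Q(x,f)=0$. Then
$h=\partial_yQ(x,f)\neq0$. Choose $B$ so small that the graph of $f$
over $B$ lies in $B'$. Let $P\in(R'_d)^n$ be such that $P(x,f)$ has
$N$ isolated zeros in $B$. By Lemma \ref{perturb}, some
$P(x,f)-\epsilon$ has $N$ isolated zeros with $h\neq0$. Near the
corresponding points, $\{Q=0\}$ is the graph of $f$. So these points
are isolated zeros of $(P-\epsilon,Q)$, and
$N\leq b_{R'}(\max(d,\deg Q))$.

Suppose now that $f$ is transcendental over $A$. Write
$\partial_jf=g_j(x,f)$ with $g_j\in A[y]$, and put
$\omega=dy-\sum_jg_j\,dx_j$. The elements
$$
\partial_kg_j+g_k\partial_yg_j-\partial_jg_k-g_j\partial_yg_k
$$
of $A[y]$ vanish at $y=f$, since
$\partial_k\partial_jf=\partial_j\partial_kf$. Hence they are zero,
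that is, $\omega$ is integrable. The theorem of Frobenius holds for
analytic forms over a complete field of characteristic zero
(\cite{Bo}, \S9). So there are analytic $\phi$ and $\mu$ near $a'$
with
$$
d\phi=\mu\omega,\qquad\phi(a')=0,\qquad\mu(a')\neq0.
$$
Take $B'$ so small that $\phi$ is analytic and $\mu$ is a unit on it.
The function $\phi(x,f(x))$ has differential zero and vanishes at $a$,
so it vanishes identically. Choose $B$ so that the graph of $f$ over
$B$ lies in the polydisc concentric with $B'$ whose radius is $|p|$
times that of $B'$. Proposition \ref{step} gives
$b_R(d)\leq c\,b_{R'}(cd)^{12}$.
\end{proof}

For the exponential function the polydisc can be prescribed.

\begin{thm}\label{bezoutexp}
Let $\delta\in p^\bQ$ with $\delta<p^{-1/(p-1)}$. There is a constant
$C$ such that any $n$ polynomials over $\Cp$ of degree at most $d$ in
$x_1,\dots,x_n,e^{x_1},\dots,e^{x_n}$ have at most $Cd^{2n\cdot12^n}$
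isolated common zeros with all $|x_i|\leq\delta$. For $\delta=|2p|$
the constant $C$ can be taken to depend only on $n$.
\end{thm}

\begin{proof}
Choose $p^{-1/(p-1)}>\delta_0>\dots>\delta_n=\delta$ in $p^\bQ$. Let
$R^{(r)}$ be generated by $x_1,\dots,x_n$, $y_{r+1},\dots,y_n$ and
$e^{x_1},\dots,e^{x_r}$, on the polydisc $|x_i|\leq\delta_r$,
$|y_j-1|\leq\delta_r$. Then $b_{R^{(0)}}(d)\leq d^{2n}$. Recall that
$|e^x-1|=|x|$ on these discs. So we pass from $R^{(r-1)}$ to $R^{(r)}$
by Proposition \ref{step}, with
$$
\phi=y_re^{-x_r}-1,\quad\mu=e^{-x_r},\quad\omega=dy_r-y_r\,dx_r,\quad
\rho=\delta_r/\delta_{r-1}.
$$
If $\delta=|2p|$ we may take $\delta_r=\delta p^{(n-r)/3n}$. Then
$\log(1/\rho)\geq(\log2)/3n$ for every $p$.
\end{proof}

\begin{rem}
We have made no attempt to optimize the exponents. Khovanskii's real
bound has exponent $n+r$, and we do not know whether this exponent is
valid in Theorem \ref{bezout}.
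\end{rem}

\section{Rational points}\label{countsec}

In this section $K\subset\Cp$ is a finite extension of $\Qp$ with
valuation ring $\Ko$, and $F\subset K$ is a number field.

\subsection{Definitions and main results}

\begin{defn}[Transcendental part]\label{defalgpart}
For $X\subset K^n$, let $X^\alg$ be the union of the one-dimensional
$K$-analytic submanifolds of $K^n$ that are contained both in $X$ and
in some algebraic curve. Put $X^\tr=X\setminus X^\alg$. Write
$X^\tr(F,H)$ for the set of points of $X^\tr$ whose coordinates lie in
$F$ and have absolute multiplicative Weil height at most $H$.
\end{defn}

Such a submanifold is locally semialgebraic. Our bounds therefore also
hold when the algebraic part is defined as the union of the
semialgebraic subsets of $X$ of pure dimension one.

\begin{defn}[Locally Pfaffian algebra]
Let $f_1,\dots,f_r$ be power series over $K$ converging on $\bD^N$,
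and suppose that $R=K[x_1,\dots,x_N,f_1,\dots,f_r]$ is closed under
partial derivatives. Define $R_d$ as in Definition \ref{defalg}. We
call $R$ \emph{locally Pfaffian} if, near each point of $(\Ko)^N$, the
$f_i$ are polynomials over $\Cp$ in $x$ and the members of a Pfaffian
chain.
\end{defn}

\begin{thm}[Existential sets]\label{count}
Let $R$ be locally Pfaffian, and let $\pi\colon K^N\to K^n$ be a
coordinate projection. There are constants $C$ and $\kappa$, depending
only on $R$ and $F$, with the following property. Let $Y$ be a
relatively open subset of the set of common zeros in $(\Ko)^N$ of a
family of elements of $R_d$, and let $X=\pi(Y)$. Then
$$
\#X^\tr(F,H)\leq C(d\log H)^\kappa\qquad(d\geq1,\ H\geq3).
$$
\end{thm}

\begin{thm}[Wilkie's conjecture over $\Zp$]\label{wilkie}
Let $f_1,\dots,f_r$ be strictly convergent power series over $\Zp$
that form a Pfaffian chain, for example the single function
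$\exp(2px)$. Let $X\subset\Zp^n$ be definable, with parameters, in
$(\Zp,+,\cdot,f_1,\dots,f_r)$, and let $F\subset\Qp$ be a number
field. Then there are constants $C$ and $\kappa$ such that
$$
\#X^\tr(F,H)\leq C(\log H)^\kappa\qquad(H\geq3).
$$
\end{thm}

We prove these after three lemmas.

\subsection{Pieces and interpolation}\label{pieces}

By Theorem \ref{bezout}, each point of $(\Ko)^N$ is the center of a
polydisc $B\subset\bD^N$, with radius a power of $p$, on which the
B\'ezout function $b$ of $\Cp[x,f_1,\dots,f_r]$ is bounded by a
polynomial. Let $B'$ be the concentric polydisc whose radius is $|p|$
times that of $B$. Finitely many such $B'$ cover $(\Ko)^N$. Moreover,
$(\bigcup X_i)^\tr\subset\bigcup X_i^\tr$. So in proving Theorem
\ref{count} we may assume that $Y\subset B'$ for one of them.

We change coordinates over $K$ so that $B=\bD^N$ and $B'=p\bD^N$. The
components $\pi_1,\dots,\pi_n$ of $\pi$ become polynomials of degree
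at most $1$ over $\Ko$. From now on, polynomial bounds and the
constants $c,c_1,c_2$ depend only on $R$, $B$ and $F$.

\begin{defn}[Piece]
A \emph{piece of dimension $e$ and degree $d$} is given by
$G_1,\dots,G_{N-e}\in R_d$ and a choice of $N-e$ of the variables. It
is the set
$$
M=\{y\in B: G(y)=0,\ J(y)\neq0\},
$$
where $J$ is the Jacobian determinant of $G$ with respect to the
chosen variables. We write $M_y$ for the germ of $M$ at $y$.
\end{defn}

Thus $B$ itself is a piece, and a piece of degree $d$ also has degree
$d'$ for all $d'\geq d$. A piece is smooth and defined over $K$. The
$e$ remaining variables, say $x_1,\dots,x_e$, are local coordinates on
it. For $i\leq e$, let $W_iQ$ be the Jacobian determinant of $(G,Q)$
with respect to the chosen variables and $x_i$. On $M$ the derivation
$W_i$ is $J\,\partial/\partial x_i$, in these local coordinates. We
have $W_iR_{d'}\subset R_{d'+cd}$ for all $d'$.

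\begin{lem}[Lowering the dimension]\label{down}
Let $M$ be a piece of dimension $e\geq1$ and degree $d$, and let
$Q\in R_d$. The points $y\in M$ such that $Q$ vanishes at $y$, but not
on $M_y$, are covered by pieces of dimension $e-1$ whose number and
degrees are bounded by a polynomial in $d$.
\end{lem}

\begin{proof}
Let $m\geq1$ be the order of $Q$ on $M$ at such a point $y$. In the
local coordinates choose a line through $y$ on which $Q$ has order
$m$. For small $\epsilon\neq0$, the equation $Q=\epsilon$ has $m$
distinct solutions on this line near $y$. They are isolated zeros of
$G$, $Q-\epsilon$ and $e-1$ polynomials of degree one. Hence
$m\leq b(d)$.

All derivatives of $Q$ on $M$ of order less than $m$ vanish at $y$,
and one of order $m$ does not. So there are $i$ and a multi-index
$\beta$ of length $m-1$ such that
$Q_\beta=W_1^{\beta_1}\cdots W_e^{\beta_e}Q$ satisfies $Q_\beta(y)=0$
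and $W_iQ_\beta(y)\neq0$. Thus $y$ lies on the piece given by
$(G,Q_\beta)$, with $x_i$ added to the chosen variables. There are at
most $e\,b(d)^e$ pairs $(\beta,i)$, and $Q_\beta$ has degree at most
$d+cd\,b(d)$.
\end{proof}

For a piece $M$ of dimension $e$, let $Z_M$ be the union of the
irreducible components of $\{G=0\}\subset B$ that meet $M$. It is an
affinoid of pure dimension $e$, and $Z_M\setminus M$ has smaller
dimension.

\begin{lem}\label{degree}
If $M$ has degree $d$, then every finite linear map
$\ell\colon Z_M\to\bD^e$ has degree at most $b(d)$. In particular,
$Z_M$ has at most $b(d)$ irreducible components.
\end{lem}

\begin{proof}
A general fiber $\ell^{-1}(a)$ lies in $M$. So its points are isolated
zeros of $(G,\ell-a)$. Now use Proposition \ref{norm}.
\end{proof}

\begin{lem}[Interpolation]\label{interpolate}
Let $M$ be a piece of degree $d$, let $q\geq1$, and let $\theta$
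consist of $q+1$ of the components of $\pi$. Let
$\Sigma\subset M\cap B'$ be a finite set. Suppose that for each
$y\in\Sigma$ the map $\pi$ has constant rank $q$ on $M_y$, and the
coordinates of $\theta(y)$ lie in $F$ and have height at most $H$,
where $H\geq3$. Then there is a nonzero polynomial over $F$ that
vanishes on $\theta(\Sigma)$ and whose degree is bounded by a
polynomial in $d$ and $\log H$.
\end{lem}

\begin{proof}
Put $Z=Z_M$ and $e=\dim M$. For $y\in\Sigma$, let $\Phi_y$ be the
irreducible component through $y$ of $Z\cap B'\cap\pi^{-1}(\pi(y))$.
It is a closed analytic subset of $B'$ of dimension $e-q$. As $\Sigma$
is finite, Proposition \ref{norm} gives a linear map $(\ell,\ell')$
with coefficients in $\bD$, where $\ell$ has $e-q$ components and
$\ell'$ has $q$, such that
\begin{itemize}
\item[(a)] $(\ell,\ell')\colon Z\to\bD^e$ is finite, and
\item[(b)] $\ell$ maps each $\Phi_y$ onto $p\bD^{e-q}$.
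\end{itemize}
Indeed, these amount to finitely many nonempty open conditions on the
reduction of the matrix. By (b), each $\Phi_y$ contains a point $y^*$
with $\ell(y^*)=0$. Note that $y^*\in Z\cap B'$ and
$\theta(y^*)=\theta(y)$.

Let $\Delta\leq b(d)$ be the degree of the map in (a). By Proposition
\ref{norm}(iii), each coordinate $x_i$ satisfies on $Z$ a monic
equation of degree $\Delta$ whose coefficients are power series in
$(\ell,\ell')$ over $\bD$. Divide by these equations and put $\ell=0$.
We find that on $Z\cap\{\ell=0\}$ every monomial in $\theta$ is a
convergent linear combination, with coefficients in $\bD$, of the
functions
$$
(\ell')^\beta x^\nu,\qquad\beta\in\mathbb N^q,\quad
\nu\in\{0,\dots,\Delta-1\}^N.
$$
Let $k\geq1$. At most $\Delta^Nk^q$ of these functions have $\beta$ of
length less than $k$. The others have absolute value at most $p^{-k}$
on $B'$.

Consider the $s=(D+1)^{q+1}$ monomials in $\theta$ of degree at most
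$D$ in each variable, where $D\geq1$. Suppose that
\begin{equation}\label{rankcond}
s\geq2\Delta^Nk^q.
\end{equation}
Let $\delta$ be the determinant of the values of these monomials at
any $s$ points of $\Sigma$. Computing the values at the points $y^*$,
we see that the matrix is $A_1+p^kA_2$, where $A_1$ and $A_2$ have
entries in $\bD$ and $A_1$ has rank at most $s/2$. Expanding by
multilinearity in the columns gives
$$
|\delta|\leq p^{-ks/2}.
$$

On the other hand $\delta\in F$. It is a sum of $s!$ signed monomials
in $s(q+1)$ numbers of height at most $H$, of degree at most $D$ in
each. So its logarithmic height is at most $s\log s+s(q+1)D\log H$. If
$\delta\neq0$, Liouville's inequality gives
$$
\tfrac12k\log p\leq[F:\bQ]\,(q+1)\big(\log(D+1)+D\log H\big).
$$
This fails for $k=\lceil c_1D\log H\rceil$, with $c_1$ large enough.
For this $k$, condition (\ref{rankcond}) holds with
$D=\lceil c_2\Delta^N(\log H)^q\rceil$, with $c_2$ large enough. Then
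all the determinants $\delta$ vanish. So the $s$ monomials are
linearly dependent over $F$ as functions on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
We keep the reductions made at the start of Section \ref{pieces}. The
set $X^\tr(F,H)$ is finite. Choose one preimage in $Y$ of each of its
points, and let $\Sigma$ be the set of these preimages. Thus $\pi$ is
injective on $\Sigma$. We prove the following by induction on $e$.

\emph{If $M$ is a piece of dimension $e$ and degree $d'\geq d$, then
$\#(\Sigma\cap M)$ is bounded by a polynomial in $d'$ and $\log H$.}

The theorem is the case $M=B$. If $e=0$, then $\#M\leq b(d')$. Let
$e\geq1$. For $y\in\Sigma\cap M$, let $q=q(y)$ be the size of the
largest minor of the matrix $(W_i\pi_j)$ that does not vanish on
$M_y$. This is the generic rank of $\pi$ on $M_y$. We divide
$\Sigma\cap M$ into four classes, placing each point in the first one
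that applies.

\emph{Class 1: one of the equations of $Y$ does not vanish on $M_y$.}
Since $\Sigma$ is finite and $K$ is infinite, there is a $K$-linear
combination $Q$ of the equations that vanishes on none of these germs.
It vanishes on $\Sigma$. Apply Lemma \ref{down} and the induction
hypothesis.

\emph{Class 2: the rank of $\pi$ on $M$ at $y$ is less than $q$.} Then
some minor of $(W_i\pi_j)$ vanishes at $y$ but not on $M_y$. The
number of minors is bounded in terms of $N$, and their degrees are at
most a constant times $d'$. Apply Lemma \ref{down} to each minor, and
use the induction hypothesis.

For the remaining points $y$, the map $\pi$ has constant rank $q$ on
$M_y$, and all $K$-points of $M$ near $y$ lie in $Y$.

\emph{Class 3: $q=0$.} Then $\pi$ is constant on the irreducible
component of $Z_M$ through $y$. Each component contains at most one
such point, so by Lemma \ref{degree} there are at most $b(d')$ of
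them.

\emph{Class 4: $q\geq1$.} We claim that some $q+1$ components of $\pi$
are algebraically independent over $K$ on $M_y$. By the constant rank
theorem, $\pi$ maps a small neighborhood of $y$ in $M(K)$ onto a
$K$-analytic manifold $U\subset X$ of dimension $q$. We may assume
that $U$ is a graph over the first $q$ coordinates $T_1,\dots,T_q$. If
the claim fails, then for each $j>q$ a nonzero polynomial
$P_j(T_1,\dots,T_q,T_j)$ vanishes on $U$. Choose a line over $K$ in
$K^q$, through the image of $\pi(y)$, such that every $P_j$ remains
nonzero when $(T_1,\dots,T_q)$ is restricted to it. A general line has
this property. On the part of $U$ above this line, every coordinate is
algebraic over the parameter of the line. So $\pi(y)\in X^\alg$, which
contradicts the choice of $\Sigma$. This proves the claim.

Subdivide Class 4 according to $q$ and a tuple $\theta$ of $q+1$
independent components. The number of subclasses is bounded in terms
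of $n$. For each of them, Lemma \ref{interpolate} gives a nonzero
polynomial $P$ over $F$, of degree polynomial in $d'$ and $\log H$,
such that $Q=P\circ\theta$ vanishes at all its points. By
independence, $Q$ does not vanish on $M_y$ for any of these points.
Apply Lemma \ref{down}, with $d'$ increased to the degree of $Q$ if
necessary, and use the induction hypothesis.
\end{proof}

\subsection{Definable sets}

Let $g$ be a strictly convergent power series over $\Zp$. Let $E$ be a
finite extension of $\Qp$, and $\beta_1,\dots,\beta_m$ a $\Zp$-basis
of its valuation ring. The \emph{decomposition functions} of $g$ for
this basis are the strictly convergent series $g_i$ over $\Zp$ defined
by
$$
g\Big(\sum_i\beta_ix^{(i)}\Big)=
\sum_i\beta_i\,g_i(x^{(1)},\dots,x^{(m)}),
$$
where the $x^{(i)}$ are tuples of variables. We use the following
consequence of the model completeness theorem of \cite{Ma}. For the
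exponential function it is due to Macintyre.

\begin{thm}[Macintyre, Mariaule]\label{mc}
Let $\cF$ be a family of strictly convergent power series over $\Zp$
that is closed under partial derivatives. Every set definable in
$(\Zp,+,\cdot,\cF)$ is existentially definable in the expansion of
this structure by the predicates for $k$-th powers, $k\geq1$, and by
the decomposition functions of the members of $\cF$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{wilkie}]
Since the $f_j$ have coefficients in $\Qp$, the polynomials that
express their derivatives can be taken over $\Qp$. Let $\cF$ be the
set of elements of $\Qp[x,f_1,\dots,f_r]$ whose coefficients lie in
$\Zp$. It contains the constants in $\Zp$ and is closed under partial
derivatives. So Theorem \ref{mc} applies to $X$.

The power predicates and their negations are existentially definable
in the ring language, with constants, because the $k$-th powers have
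finite index in $\Qp^\times$. The decomposition functions of a member
of $\cF$ are polynomials over $\Qp$ in the variables and in the
decomposition functions of $f_1,\dots,f_r$. Introduce a new variable
for each subterm. We find that $X$ is a finite union of projections of
sets
$$
Y=\{y\in\Zp^N: Q_1(y)=\dots=Q_s(y)=0,\ Q_0(y)\neq0\}.
$$
Here the $Q_i$ lie in the $\Qp$-algebra $R$ generated by the variables
and by the decomposition functions of $f_1,\dots,f_r$, taken for
finitely many bases (including that of $E=\Qp$) and applied to
finitely many tuples of variables.

For a given basis, the matrix $(\tau(\beta_i))$ is invertible, where
$\tau$ runs over the $\Qp$-embeddings of $E$ in $\Cp$. Hence the
$\Cp$-algebra generated by $R$ is generated by the variables and by
the functions $f_j(\sum_i\tau(\beta_i)x^{(i)})$. These form a
concatenation of Pfaffian chains on $\bD^N$. In particular this
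algebra is closed under partial derivatives. So is $R$, since a series
over $\Qp$ in the $\Cp$-span of $R$ lies in $R$. Thus $R$ is locally
Pfaffian, and Theorem \ref{count} applies to each of the finitely many
sets $Y$.
\end{proof}

\end{document}
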